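\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathfrak H}
\newcommand{\D}{\mathcal D}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Ac}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\Xp}{X^{\mathsf{perf}}}
\newcommand{\ddc}{\mathrm{d}\mathrm{d}^c}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\im}{Im}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
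\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}[introthm]
\renewcommand{\theintrothm}{\Alph{introthm}}

\title{Perfect cones and canonical models of locally symmetric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the canonical model, in the sense of birational geometry, of a noncompact arithmetic quotient of a Hermitian symmetric domain. We prove an ampleness criterion on the perfect cone compactification that is uniform in the arithmetic group. It identifies this compactification with the canonical model for every irreducible neat quotient of dimension greater than $30$, for the moduli space of abelian varieties of dimension $g\geq 12$ with a polarization of any type, and for every orthogonal modular variety of dimension $n\geq 13$ whose group contains no reflection. The last two bounds are optimal.
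\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Locally symmetric varieties and perfect cones}
Let $G$ be a $\QQ$-simple adjoint group whose symmetric space $\D$ is Hermitian, and let $\Gamma\subset G(\QQ)^+$ be an arithmetic subgroup. The quotient
$$
X=\Gamma\backslash\D
$$
is a quasi-projective variety \cite{BB}. We always assume that it is not compact. The group $G$ is the restriction of scalars of an absolutely simple group $G_0$ over a totally real field $F$. We write
$$
f=[F:\QQ]\,,\qquad h=\text{the dual Coxeter number of }G_0\,.
$$
Then $\D$ has $f$ irreducible factors, and $h$ can be read off from any one of them:
$$
\begin{array}{c|cccccc}
\text{real form}&\Sp_{2g}(\RR)&\SU(p,q)&\SO(2,n)&\SO^*(2n)&E_6&E_7\\ \hline
h&g+1&p+q&n&2n-2&12&18
\end{array}
$$

Each cusp of $X$ comes with a lattice and an open convex cone, and a toroidal compactification depends on a choice of fans in these cones \cite{AMRT}. One choice is intrinsic. Take the convex hull of the nonzero lattice points in the closed cone, and use the cones over its faces. The result is the \emph{perfect cone compactification} $\Xp$, a normal projective variety. It carries two natural $\QQ$-line bundles: the bundle $L$ of automorphic forms of canonical weight, and the boundary class $D$; see \S\ref{s:perfect}. If $\Gamma$ is neat, then $D$ is the reduced boundary divisor and the canonical class is $L-D$.

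\subsection{The canonical model}
Tai \cite[Chapter IV]{AMRT} and Mumford \cite{Mum77} showed that $X$ is of general type once $\Gamma$ is small enough. It then has a \emph{canonical model} \cite{BCHM}, the unique projective variety birational to $X$ with canonical singularities and ample canonical class. The general theory does not say what this model is.

\begin{problem}\label{problem}
Describe the canonical model of $X$. When is it a toroidal compactification?
\end{problem}

Shepherd-Barron \cite{SB06} solved Problem \ref{problem} for principally polarized abelian varieties, following work of Hulek \cite{Hul00} in genus $2$ and $3$: the canonical model of $\Ac_g$ is $\Ac_g^{\mathsf{perf}}$ for $g\geq12$. His proof relies on theta functions. Bakker and Tsimerman \cite{BT18a} showed that the smooth toroidal compactification of a ball quotient of dimension at least $6$ has ample canonical class. In that case the boundary components are points and there is no fan to choose.

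For other groups, the general results known to us concern the Kodaira dimension \cite{Tai95, GHS07, Ma18} or positivity modulo the boundary \cite{BT18b, Bru20, Cad22}. To find the canonical model, one must also control the curves that lie inside the boundary.

Our main result does this for every $G$ and every $\Gamma$. It involves a real number $w=w(\Gamma)$, the \emph{width} of $\Gamma$ (Definition \ref{def:width}), which always satisfies $w\geq1$.

\begin{introthm}\label{thm:main}
The class $L-aD$ is ample on $\Xp$ for
$$
0<a<\frac{wfh}{4\pi}\,.
$$
In particular, $L-D$ is ample for every arithmetic group $\Gamma$ as soon as $fh\geq13$.
\end{introthm}

\subsection{Neat groups}
When $\Gamma$ is neat, the singularities of $\Xp$ are canonical, and Theorem \ref{thm:main} answers Problem \ref{problem} outside a finite list of domains.

\begin{introthm}\label{thm:neat}
Let $\Gamma$ be neat. Suppose that $fh\geq13$, or that $F=\QQ$ and $h\geq6$. Then $X$ is of general type, and its canonical model is $\Xp$.
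\end{introthm}

\begin{introcor}\label{cor:30}
The conclusion of Theorem \ref{thm:neat} holds for every neat $\Gamma$ if $\dim X>30$, and for every neat $\Gamma$ if $G$ is of exceptional type.
\end{introcor}

\subsection{Abelian varieties with an arbitrary polarization}
Let $\Ac_{g,\delta}$ be the coarse moduli space of complex abelian varieties of dimension $g$ with a polarization of type $\delta=(d_1,\ldots,d_g)$. Tai \cite{Tai95} proved that $\Ac_{g,\delta}$ is of general type for all $\delta$ if $g\geq16$, and for certain $\delta$ if $g\geq 8$. We extend Shepherd-Barron's theorem to all polarizations, with no loss in the range of $g$.

\begin{introthm}\label{thm:siegel}
Let $g\geq12$, and let $\Gamma$ be the image of any arithmetic subgroup of $\Sp_{2g}(\QQ)$. Then $\Xp$ is the canonical model of $X$. In particular, for every $\delta$, the variety $\Ac_{g,\delta}$ is of general type with canonical model $\Ac_{g,\delta}^{\mathsf{perf}}$.
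\end{introthm}

\subsection{Orthogonal modular varieties}
Let $V$ be a rational quadratic space of signature $(2,n)$. By a \emph{reflection} we mean an element $\pm\sigma\in\mathrm O^+(V)$, where $\sigma$ is the reflection in a negative vector.

\begin{introthm}\label{thm:orthogonal}
Let $n\geq13$, and let $\Gamma$ be the image of an arithmetic subgroup of $\mathrm O^+(V)$ that contains no reflection. Then $X$ is of general type, and its canonical model is $\Xp$.
\end{introthm}

\begin{introcor}\label{cor:K3}
For every $d\geq1$ and $m\geq3$, the canonical model of the period space of polarized K3 surfaces of degree $2d$ with full level $m$ structure is its perfect cone compactification. The same holds for the period spaces of cubic fourfolds and of polarized hyperk\"ahler manifolds of $\mathrm{K3}^{[k]}$ or OG10 type, with level $m\geq3$.
\end{introcor}

The variety $\Xp$ is not the canonical model of $\Ac_{11,\delta}$, and Theorem \ref{thm:orthogonal} fails for $n=12$; see Proposition \ref{prop:sharp}. We do not determine the canonical model for groups with reflections, such as the group of K3 surfaces without level structure. Theorem \ref{thm:main} applies to them, but their canonical class differs from $L-D$ by a branch divisor.

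\subsection{Organization of the paper}
We prove Theorem \ref{thm:main} by modifying the Bergman potential near the cusps. This idea is due to Hwang and To \cite{HT06}. Bakker and Tsimerman \cite{BT18a, BT18b} combined it with versions of Shimizu's lemma \cite{Shi63} in $\QQ$-rank one, where the cusps have disjoint neighborhoods. In higher rank the neighborhoods overlap. Instead of gluing local potentials, we take a single infimum over all cusps, and apply Kiselman's minimum principle.

In \S\ref{sec:notation} we recall the structure of the cusps and prove a Shimizu lemma in arbitrary rank. The potential is constructed in \S\ref{sec:proof}. In \S\ref{sec:sing} we bound the discrepancies of $\Xp$, and in \S\ref{sec:applications} we deduce Theorems \ref{thm:neat}, \ref{thm:siegel} and \ref{thm:orthogonal}.

\section{Notation and preliminary remarks}\label{sec:notation}

Let $\g$ be the Lie algebra of $G$. It is a Lie algebra over $F$, and $\g_\RR=\bigoplus_v\g_v$, where $v$ runs over the real places of $F$. No $\g_v$ is compact, since $G$ is isotropic. Let $B:\g\times\g\to F$ be the Killing form over $F$, divided by $2h$. We write $B_v$ for its extension to $\g_v$, and $B_\RR=\sum_vB_v$. With this normalization, $B_\RR$ restricts to the trace form on the $\mathfrak{sl}_2$ of a long root.

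For $x\in\D$, let $H_x\in\g_\RR$ be the central element of the isotropy algebra that acts on $T_x\D$ as the complex structure. The Cartan involution at $x$ is $\theta_x=\exp(\pi\ad H_x)$, and we put $\|M\|_x^2=-B_\RR(M,\theta_xM)$. We use $\ddc=\frac{i}{2\pi}\partial\overline\partial$, and $\HH$ is the upper half-plane.

\subsection{Cusps}
A \emph{cusp} is a maximal proper $\QQ$-parabolic subgroup $P\subset G$. Let $U_P\subset\g_\RR$ be the Lie algebra of the center of its unipotent radical, and let $C_P\subset U_P$ be the associated open cone. It is a symmetric cone; let $r=r_P$ be its rank and $\Delta_P$ its determinant, which is defined up to a positive scalar. We use the following standard facts from \cite[Chapters II and III]{AMRT} and \cite[Chapter III]{FK94}.

\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} The open subset $\D_P=\exp(U_{P,\CC})\D$ of the compact dual is the product of $U_{P,\CC}$ with a domain in an affine space. In the resulting coordinates $(z,b)$, the group $\exp(U_{P,\CC})$ acts by translating $z$. There is a $P(\RR)^+$-equivariant map $\Phi_P:\D_P\to U_P$ with
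$$
\Phi_P(\exp(\zeta)x)=\Phi_P(x)+\im\zeta\,,\qquad\D=\Phi_P^{-1}(C_P)\,.
$$
Any Levi subgroup of $P(\RR)^+$ acts transitively on $C_P$.

\item\label{S2} Let $x\in\D$ and $M\in U_P$. There are $r$ commuting $\theta_x$-stable long root subalgebras $\mathfrak{sl}_2(\RR)\subset\g_\RR$, and an equivariant holomorphic map $\HH^r\to\D$ sending $(i,\ldots,i)$ to $x$, such that
$$
\Phi_P(x)=\sum_je_j\,,\qquad M=\sum_jt_je_j\quad\text{for some }t_j\in\RR\,.
$$
Here $e_j\in U_P$ is the matrix $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ in the $j$-th subalgebra. An element $\sum s_je_j$ lies in $C_P$ if and only if all $s_j>0$, and its determinant is a constant multiple of $\prod s_j$.

\item\label{S3} The cones $C_P$ are pairwise disjoint. Every nonzero rational point of $\overline C_P$ lies in some $C_Q$. If $C_Q$ meets $\overline C_P$, then $\overline C_Q$ is a face of $\overline C_P$.

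\item\label{S4} The roots of a maximal $\QQ$-split torus $S$ form a system of type $C$ or $BC$, with standard coordinates $\epsilon_i$. The cusps containing $S$ are indexed by the nonempty sets $I\subset\{\pm\epsilon_i\}$ with $I\cap(-I)=\emptyset$, and $U_I$ is the sum of the root spaces of $\alpha+\beta$ for $\alpha,\beta\in I$. If $J\subset I$, then $C_J\subset\overline C_I$, and the projection $U_I\to U_J$ along root spaces maps $C_I$ onto $C_J$.
\end{enumerate}

Let $\omega$ be the Chern form of the invariant metric on the canonical bundle of $\D$. It is a K\"ahler form. For each cusp it has the $\exp(U_P)$-invariant potential
$$
\rho_P=-\log\|dz\wedge db\|^2\,,\qquad\ddc\rho_P=\omega\,,
$$
where $dz\wedge db$ is the coordinate volume form of \ref{S1}.

\begin{definition}
The \emph{length} of $M\in\g_\RR$ at $x\in\D$ is $\mu_x(M)=-2B_\RR(H_x,M)$.
\end{definition}

The length is linear in $M$. On $\HH$, the length of $\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$ at $z$ is $1/\im z$.

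\begin{lemma}\label{lem:length}
Let $x\in\D$ and $M,N\in\overline C_P$, and write $\Phi=\Phi_P(x)$.
\begin{enumerate}[label=(\alph*)]
\item $\mu_x(M)=\frac{d}{dt}\big|_{t=0}\log\Delta_P(\Phi+tM)$.
\item The components $M_v\in\g_v$ satisfy $\|M_v\|_x\leq\mu_x(M_v)$. In particular, $\|M\|_x\leq\mu_x(M)$.
\item $\mu_{\exp(iN)x}(M)\leq\mu_x(M)$.
\item $\rho_P(\exp(iN)x)=\rho_P(x)-h\log\big(\Delta_P(\Phi+N)/\Delta_P(\Phi)\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M=\sum t_je_j$ as in \ref{S2}, so that $t_j\geq0$. Since $\HH^r\to\D$ is holomorphic, $H_x$ is the sum of the matrices $\frac12\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ in the $r$ subalgebras and of an element that centralizes them. That element is orthogonal to them, so
$$
\mu_x(M)=\sum t_j\,,\qquad\|M\|_x^2=\sum t_j^2\,.
$$
Each $e_j$ lies in a single $\g_v$, and (a) and (b) follow.

The Hessian of $-\log\Delta_P$ at any point of $C_P$ is an inner product for which $C_P$ is self-dual \cite[Chapter III]{FK94}. It is therefore nonnegative on $(M,N)$, which gives (c).

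The flow $\exp(itN)$ preserves $dz\wedge db$. Hence the derivative of $\rho_P$ along it is the divergence of its generator for the invariant volume. The generator is the complex structure applied to the Killing field of $N$. The covariant derivative of this Killing field at $x$ is $\ad N^+$, where $N^+$ is the $\theta_x$-invariant part of $N$. The divergence at $x$ is thus
$$
\operatorname{tr}\big(\ad H_x\circ\ad N^+\mid T_x\D\big)=2hB_\RR(H_x,N)=-h\mu_x(N)\,.
$$
Integrating and using (a), we obtain (d).
\end{proof}

\subsection{The perfect cone compactification}\label{s:perfect}
Put
$$
C^+=\{0\}\cup\bigcup_PC_P\,,\qquad C_P^+=C^+\cap\overline C_P\,,\qquad\Nc=\{M\in C^+\smallsetminus\{0\}:\exp M\in\Gamma\}\,.
$$
For $N\in C_P^+$, define
$$
\phi(N)=\sup\Big\{\sum t_j\;:\;N=\sum t_jM_j\,,\ t_j\geq0\,,\ M_j\in\Nc\cap\overline C_P\Big\}\,.
$$
By \ref{S3}, this does not depend on $P$. The function $\phi$ is $\Gamma$-invariant and homogeneous, it is superadditive on each convex cone $C_P^+$, and
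\begin{equation}\label{eq:phi-one}
\phi(M)\geq1\quad\text{for all }M\in\Nc\,.
\end{equation}
By \cite[\S II.5]{AMRT}, $\phi$ is finite and piecewise linear, and its domains of linearity and their faces form a $\Gamma$-admissible collection of fans. These are the \emph{perfect cones}. Each is spanned by finitely many $M\in\Nc$ with $\phi(M)=1$. In particular, the supremum is attained.

Fix a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index, and let $X'=\Gamma'\backslash\D$. The perfect cones of $\Gamma$ define a toroidal compactification $Y_0$ of $X'$, and $\Xp$ is the quotient of $Y_0$ by $\Gamma/\Gamma'$. We also fix an equivariant projective toroidal resolution $Y\to Y_0$, with normal crossings boundary $\partial$.

Let $L$ be the log canonical bundle of $Y_0$, and let $D$ be the $\QQ$-Cartier boundary divisor defined by $\phi$. They descend to $\QQ$-line bundles on $\Xp$, and we use the same letters on $Y$, $Y_0$ and $\Xp$. The bundle $L$ is the pullback of an ample bundle on the Baily--Borel compactification \cite[\S3]{Mum77}. By Tai's projectivity theorem \cite[\S IV.2]{AMRT}, $-D$ is relatively ample on $Y_0$ over that compactification. Therefore
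\begin{equation}\label{eq:small-ample}
L-\varepsilon D\text{ is ample on }\Xp\text{ for all small }\varepsilon>0\,.
\end{equation}

We will need coordinates at a point $\xi\in\partial$. There is a cusp $P$ and a basis $N_1,N_2,\ldots$ of the lattice $\{M\in U_P:\exp M\in\Gamma'\}$ with the following properties. The first $k$ vectors lie in one perfect cone, and $N_0=N_1+\cdots+N_k$ lies in $C_P$. If $z=\sum z_jN_j$, then the functions $q_j=e^{2\pi iz_j}$ for $j\leq k$ vanish at $\xi$. Together with $b$ and the other $z_j$, they are local coordinates on $Y$. The differentials of the components of $z$ and $b$ form a frame of $\Omega^1_Y(\log\partial)$, and
$$
D=\sum_{j\leq k}\phi(N_j)\{q_j=0\}\,.
$$
For $\varepsilon_0$ small, every point of a punctured polydisc $\{0<|q_j|\leq\varepsilon_0\}$ around $\xi$ is the image of a point
\begin{equation}\label{eq:chart}
x=\exp\Big(i\sum_{j\leq k}y_jN_j\Big)x'\,,\qquad y_j\geq0\,,\qquad|q_j(x)|=\varepsilon_0e^{-2\pi y_j}\,,
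\end{equation}
where $x'$ ranges over a compact subset of $\D$.

\subsection{Pairs of cusps}
The arithmetic input for Theorem \ref{thm:main} is the next proposition.

\begin{proposition}\label{prop:pairs}
Let $M,M'\in\Nc$, and put $\beta=-B(M,M')\in F$.
\begin{enumerate}[label=(\alph*)]
\item If $\beta=0$, then $M$ and $M'$ lie in a common cone $\overline C_Q$.
\item If $\beta\neq0$, then $\beta$ is a totally positive algebraic integer.
\item If $\beta\neq0$, $F=\QQ$, $h\geq3$ and $\Gamma$ is neat, then $\beta\geq5$.
\end{enumerate}
\end{proposition}

\begin{proof}
Any two $\QQ$-parabolic subgroups contain a common maximal $\QQ$-split torus $S$. So in the notation of \ref{S4} we have $M\in C_I$ and $M'\in C_{I'}$. Let $J=I\cap(-I')$. If $J$ is empty, then $M$ and $M'$ lie in $\overline C_{I\cup I'}$, and $\beta=0$.

Assume that $J$ is not empty. The set $K=(I\smallsetminus J)\cup(I'\smallsetminus(-J))$ is disjoint from $-K$ and from $\pm J$. Choose a one-parameter subgroup of $S$ on which the elements of $K$ are positive and the elements of $J$ vanish. In the limit, it conjugates $M$ and $M'$ to their projections $\overline M\in C_J$ and $\overline M{}'\in C_{-J}$. Passing to this limit changes neither $\beta$ nor the characteristic polynomial of $\Ad\gamma$, where $\gamma=\exp M\exp M'\in\Gamma$.

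Choose $x\in\D$ whose Cartan involution inverts $S$, so that $\theta_xC_{-J}=C_J$. We may move $x$ by the common Levi subgroup of the two cusps $\pm J$, and so assume that $\Phi_J(x)=\overline M$. Applying \ref{S2} to $\theta_x\overline M{}'$, we get
$$
\overline M=\sum e_j\,,\qquad\overline M{}'=\sum\beta_j\,\theta_xe_j\,,\qquad\beta_j>0\,.
$$
The image of $\beta$ at a place $v$ is the sum of the $\beta_j$ with $e_j\in\g_v$. There is at least one such $j$, because the rational element $\overline M$ has a nonzero component in each $\g_v$. Thus $\beta$ is totally positive, which completes the proof of (a).

The element $\exp\overline M\exp\overline M{}'$ is the image of the tuple of matrices
$$
\begin{pmatrix}1&1\\0&1\end{pmatrix}\begin{pmatrix}1&0\\-\beta_j&1\end{pmatrix}\in\SL_2(\RR)\,.
$$
Their eigenvalues $\lambda_j^{\pm1}$ satisfy $\lambda_j+\lambda_j^{-1}=2-\beta_j$. The eigenvalues of $\Ad\gamma$ are monomials in the $\lambda_j^{\pm 1}$, and they include all $\lambda_j^{\pm2}$. They are algebraic integers, because $\Gamma$ preserves a lattice in $\g$. Hence every $\beta_j$ is an algebraic integer, which proves (b).

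For (c), suppose that $\beta=\sum\beta_j\leq4$. Then all $|\lambda_j|=1$, so the eigenvalues of $\Ad\gamma$ are roots of unity by Kronecker's theorem. By neatness they all equal $1$. Since $\beta_j>0$, this forces $\lambda_j=-1$. But $G$ is not of type $A_1$, so the $\mathfrak{sl}_2$ of a long root has a vector of weight $1$ in $\g_\CC$. As $\beta_j=4$ allows only one index $j$, the number $\lambda_1=-1$ is itself an eigenvalue of $\Ad\gamma$. This is a contradiction.
\end{proof}

\begin{definition}\label{def:width}
The \emph{width} of $\Gamma$ is
$$
w=\min\big\{|\Nm_{F/\QQ}B(M,M')|^{1/2f}\;:\;M,M'\in\Nc\,,\ B(M,M')\neq0\big\}\,.
$$
The set of \emph{short} elements at $x\in\D$ is $\Nc(x)=\{M\in\Nc:\mu_x(M)<wf\}$.
\end{definition}

By Proposition \ref{prop:pairs}, we always have $w\geq1$, and $w\geq\sqrt5$ under the hypotheses of part (c).

\begin{lemma}\label{lem:shimizu}
The elements of $\Nc(x)$ are pairwise $B$-orthogonal. Any set of pairwise $B$-orthogonal elements of $\Nc$ lies in a single cone $\overline C_P$.
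\end{lemma}

\begin{proof}
Let $M,M'\in\Nc(x)$. The Cauchy--Schwarz inequality and Lemma \ref{lem:length}(b) give the bound $|B_v(M_v,M'_v)|\leq\mu_x(M_v)\mu_x(M'_v)$. By the inequality of arithmetic and geometric means,
$$
|\Nm_{F/\QQ}B(M,M')|\leq\Big(\frac{\mu_x(M)}{f}\Big)^f\Big(\frac{\mu_x(M')}{f}\Big)^f<w^{2f}\,.
$$
Hence $B(M,M')=0$.

Now let $\Sigma$ be the semigroup generated by a nonempty pairwise orthogonal subset of $\Nc$. Elements of $\Nc$ are nilpotent, hence isotropic, so $B$ vanishes on $\Sigma\times\Sigma$. By Proposition \ref{prop:pairs}(a), \ref{S3} and induction, $\Sigma\subset\Nc$. Choose $M\in\Sigma$ lying in a cone $C_P$ of maximal dimension. For $M'\in\Sigma$, let $C_Q$ be the cone containing $M+M'$. Its closure is a face of a cone that contains $M$ and $M'$, so $M,M'\in\overline C_Q$. Then $\overline C_P$ is a face of $\overline C_Q$, and they are equal by maximality.
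\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a real number $c$ with $0<c<wf$, and put $a=hc/4\pi$. We will construct a singular metric on $L-aD$ with positive curvature and no Lelong numbers.

We call $N\in C^+$ \emph{admissible} for $x\in\D$ if $\exp(-iN)x\in\D$. For $N\in C_P^+$, this means that $\Phi_P(x)-N\in C_P$. In that case, Lemma \ref{lem:length}(a) gives
\begin{equation}\label{eq:cost}
A_x(N):=\int_0^1\mu_{\exp(-itN)x}(N)\,dt=\log\frac{\Delta_P(\Phi_P(x))}{\Delta_P(\Phi_P(x)-N)}\geq0\,.
\end{equation}
The first expression shows that $A_x(N)$ does not depend on $P$.

\begin{definition}
For $x\in\D$ and a cusp $P$, let
$$
u(x)=\inf_{N\in C^+}\big(A_x(N)-c\phi(N)\big)\,,\qquad u_P(x)=\inf_{N\in C_P^+}\big(A_x(N)-c\phi(N)\big)\,,
$$
where both infima are over admissible $N$.
\end{definition}

The function $u$ is $\Gamma$-invariant, and $u\leq u_P$. For $0<\varepsilon<1$ we have
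\begin{equation}\label{eq:bounds}
-c\phi(\Phi_P(x))\leq u_P(x)\leq r_P\log(1/\varepsilon)-c(1-\varepsilon)\phi(\Phi_P(x))\,.
\end{equation}
The lower bound holds because $\phi(N)\leq\phi(\Phi_P(x))$ for admissible $N$. For the upper bound, take $N=(1-\varepsilon)\Phi_P(x)$.

Theorem \ref{thm:main} follows from two statements about $u$, one in the interior and one at the boundary.

\begin{proposition}\label{prop:interior}
For every cusp $P$, the function $\rho_P+hu$ is plurisubharmonic and locally bounded on $\D$.
\end{proposition}

\begin{proposition}\label{prop:boundary}
In the chart \eqref{eq:chart} at a point $\xi\in\partial$, the function
$$
\psi=\rho_P+hu-a\sum_{j\leq k}\phi(N_j)\log|q_j|^2
$$
extends across $\partial$ as a plurisubharmonic function, and its Lelong number at $\xi$ is zero.
\end{proposition}

We prove them in \S\ref{s:interior} and \S\ref{s:boundary}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
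Multiply the invariant metric on $L|_{X'}$ by $e^{-hu}$, and view the result as a metric on $L-aD$. Its local weights at the boundary are the functions $\psi$. By Propositions \ref{prop:interior} and \ref{prop:boundary}, its curvature is a closed positive current on $Y$ in the class $L-aD$, with Lelong number zero at every point. A class on a projective manifold that contains such a current is nef, by Demailly's regularization theorem \cite[Corollary 6.4]{Dem92}.

Since $Y\to\Xp$ is surjective, $L-aD$ is nef on $\Xp$ for all $0<a<wfh/4\pi$. Any such class is a convex combination, with positive coefficients, of a nef class $L-a'D$ with $a'>a$ and an ample class from \eqref{eq:small-ample}. It is therefore ample. The last assertion holds because $w\geq1$ and $13>4\pi$.
\end{proof}

\subsection{Positivity in the interior}\label{s:interior}
The first step is to show that the infimum defining $u$ involves only one cusp near any given point.

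\begin{lemma}\label{lem:one-cusp}
If $\Nc(x_0)\subset\overline C_P$, then $u=u_P$ in a neighborhood of $x_0$.
\end{lemma}

\begin{proof}
For all $M\in\Nc$, Lemma \ref{lem:length}(b) gives
$$
|\mu_x(M)-\mu_{x_0}(M)|\leq2\|H_x-H_{x_0}\|_{x_0}\,\mu_{x_0}(M)\,.
$$
Since $c<wf$, there is a neighborhood of $x_0$ on which
\begin{equation}\label{eq:long}
\mu_x(M)\geq c\quad\text{for all }M\in\Nc\smallsetminus\Nc(x_0)\,.
\end{equation}
Let $x$ lie in this neighborhood. Let $N\in C_Q$ be admissible for $x$, where $Q$ is any cusp. Write $N=\sum t_jM_j$ with $t_j\geq0$, $M_j\in\Nc\cap\overline C_Q$ and $\sum t_j=\phi(N)$. Split this sum as $N=N'+N''$, where $N'$ collects the terms with $M_j\in\Nc(x_0)$. Let $t'$ and $t''$ be the two sums of coefficients.

The element $N'$ lies in $C_P^+$ and satisfies $\phi(N')\geq t'$. It is admissible, because $\Phi_Q(x)-N'=(\Phi_Q(x)-N)+N''$. By \eqref{eq:cost} for the cusp $Q$, Lemma \ref{lem:length}(a),(c) and \eqref{eq:long},
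$$
A_x(N)-A_x(N')=\int_0^1\mu_{\exp(-iN'-itN'')x}(N'')\,dt\geq\mu_x(N'')\geq ct''\,.
$$
Therefore
$$
A_x(N)-c\phi(N)\geq A_x(N')-ct'\geq A_x(N')-c\phi(N')\geq u_P(x)\,.\qedhere
$$
\end{proof}

The second step uses the following form of the minimum principle.

\begin{theorem}[Kiselman \cite{Kis78}]\label{thm:kiselman}
Let $\Omega\subset\CC^m\times\CC^l$ be a pseudoconvex open set whose fibers over $\CC^m$ are convex and invariant under translation by $\RR^l$. Let $\Psi(x,\zeta)$ be a plurisubharmonic function on $\Omega$ that does not depend on $\operatorname{Re}\zeta$. Then $\inf_\zeta\Psi(x,\zeta)$ is plurisubharmonic, or locally equal to $-\infty$, on the projection of $\Omega$.
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:interior}]
The potentials $\rho_P$ of different cusps differ by pluriharmonic functions. By Lemmas \ref{lem:shimizu} and \ref{lem:one-cusp}, it is therefore enough to treat $\rho_P+hu_P$ for each $P$. This function is locally bounded by \eqref{eq:bounds}.

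The infimum defining $u_P$ can be taken over the open cone $C_P$. Indeed, if $N\in C_P^+$ is admissible and $M\in C_P$, then $N+\varepsilon M$ is admissible for small $\varepsilon>0$. Moreover $A_x(N+\varepsilon M)\to A_x(N)$, and $\phi(N+\varepsilon M)\geq\phi(N)$.

Let $\mathcal T=U_P+iC_P$, and put
$$
\Omega=\{(x,\zeta)\in\D\times\mathcal T:\exp(-\zeta)x\in\D\}\,,\qquad\Psi(x,\zeta)=\rho_P(\exp(-\zeta)x)-hc\,\phi(\im\zeta)\,.
$$
The map $(x,\zeta)\mapsto(\exp(-\zeta)x,\zeta)$ is a biholomorphism from $\Omega$ to the Stein manifold $\D\times\mathcal T$. So $\Omega$ is pseudoconvex in the coordinates of \ref{S1}. Its fiber over $x$ is the tube over the nonempty convex set $C_P\cap(\Phi_P(x)-C_P)$. The function $\Psi$ does not depend on $\operatorname{Re}\zeta$. It is plurisubharmonic, since $\rho_P$ is plurisubharmonic and $\phi$ is concave. By Lemma \ref{lem:length}(d) and \eqref{eq:cost},
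$$
\Psi(x,iN)=\rho_P(x)+h\big(A_x(N)-c\phi(N)\big)\,.
$$
Thus $\inf_\zeta\Psi=\rho_P+hu_P$, and Theorem \ref{thm:kiselman} applies.
\end{proof}

\subsection{Growth at the boundary}\label{s:boundary}

\begin{proof}[Proof of Proposition \ref{prop:boundary}]
The function $\psi$ is plurisubharmonic off $\partial$ by Proposition \ref{prop:interior}. In the notation of \eqref{eq:chart}, and up to an additive constant,
\begin{equation}\label{eq:psi}
\psi(x)=\rho_P(x)+h\Big(u(x)+c\sum_{j\leq k}y_j\phi(N_j)\Big)\,.
\end{equation}

We first bound $\psi$ from above. Lemma \ref{lem:length}(d) gives $\rho_P(x)\leq\rho_P(x')$, which is bounded. Superadditivity gives $\phi(\Phi_P(x))\geq\sum y_j\phi(N_j)$. So \eqref{eq:bounds} shows that, for every $\varepsilon\in(0,1)$,
$$
\psi\leq C_\varepsilon+\varepsilon hc\sum_{j\leq k}y_j\phi(N_j)\,.
$$
Hence, for every $\varepsilon'>0$, the function $\psi+\varepsilon'\sum\log|q_j|$ is bounded above and extends across $\partial$ as a plurisubharmonic function. By the maximum principle in $q_1,\ldots,q_k$, it is at most the supremum of $\psi$ on the compact set where all $|q_j|=\varepsilon_0$. Letting $\varepsilon'\to0$, we see that $\psi$ is bounded above. Therefore it extends as well.

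To control the Lelong number, we need a lower bound along only one ray. Choose $x'$ so that its coordinates other than $q_1,\ldots,q_k$ are those of $\xi$, and put $x_y=\exp(iyN_0)x'$. The image of $x_y$ lies at distance $O(e^{-2\pi y})$ from $\xi$.

We have $N_0\in\Nc$, and $y\,\mu_{x_y}(N_0)\leq\mu_{x_y}(\Phi_P(x_y))=r_P$. So there is a $y_0$ with $N_0\in\Nc(x_y)$ for all $y\geq y_0$. For such $y$, any $M\in\Nc(x_y)$ lies in a common cone with $N_0$, by Lemma \ref{lem:shimizu}. By Lemma \ref{lem:length}(c), $M$ then stays short as $y$ increases. Thus the sets $\Nc(x_y)$ increase for $y\geq y_0$, and the elements of their union are pairwise orthogonal. By Lemma \ref{lem:shimizu}, the union lies in one cone $\overline C_Q$.

Lemma \ref{lem:one-cusp} and \eqref{eq:bounds} now give
$$
u(x_y)=u_Q(x_y)\geq-c\,\phi\big(\Phi_Q(x')+yN_0\big)\qquad(y\geq y_0)\,.
$$
Choose a perfect cone of maximal dimension in $U_Q$ that contains $N_0$, and let $\ell$ be the linear function that agrees with $\phi$ on it. By concavity, $\phi\leq\ell$ on $C_Q^+$. Hence
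$$
u(x_y)\geq-cy\,\phi(N_0)-c\,\ell(\Phi_Q(x'))\,.
$$
We have $\phi(N_0)=\sum\phi(N_j)$, and $\rho_P(x_y)=O(\log y)$ by Lemma \ref{lem:length}(d). So \eqref{eq:psi} gives $\psi(x_y)\geq-C\log y$ for large $y$. A positive Lelong number at $\xi$ would force $\psi(x_y)\leq-\nu y+O(1)$ for some $\nu>0$. Therefore the Lelong number is zero.
\end{proof}

\section{Singularities}\label{sec:sing}

Let $t\in G(\RR)^+$ have finite order and fix $x\in\D$. If its eigenvalues on $T_x\D$ are $e^{2\pi i\alpha_j}$ with $0\leq\alpha_j<1$, we put $\age_x(t)=\sum\alpha_j$. The Reid--Tai criterion \cite{Tai82} tests quotient singularities by means of ages. We apply the same idea to the logarithmic cotangent bundle, which avoids any analysis of the action on the toric strata.

Let $E$ be a prime divisor on a normal projective variety mapping birationally to $\Xp$. For $m$ sufficiently divisible, let $\sigma$ be a generator of $m(L-D)$ at the generic point of the center of $E$. It is an invariant rational $m$-canonical form on $Y$, and hence a rational $m$-canonical form on $\Xp$. Define
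$$
\ld(E)=1+\tfrac1m\ord_E(\sigma)\,.
$$
If $\ld(E)=1$ for all prime divisors $E\subset\Xp$, then $L-D$ is the canonical class, and $\ld$ is the usual log discrepancy.

\begin{proposition}\label{prop:ld}
For every $E$ there is an element $T\in\Gamma$ with Jordan decomposition $T=T_s\exp N$, where $N\in C^+$ and $T_s$ has finite order, and a fixed point $x\in\D$ of $T_s$, such that
$$
\ld(E)\geq\age_x(T_s)+\phi(N)\,.
$$
If $T=1$, then $\ld(E)\geq1$. If $E$ is a divisor on $\Xp$ itself, then $\ld(E)\leq1$.
\end{proposition}

\begin{proof}
Choose a smooth equivariant birational model $Y'\to Y$ containing a divisor $E'$ above $E$. The inertia group of $E'$ in $\Gamma/\Gamma'$ is cyclic, of order $e$ say. At a general point of $E'$, there are coordinates $s_1,\ldots,s_n$ with $E'=\{s_1=0\}$, such that a generator $\tau$ multiplies $s_1$ by $\zeta=\exp(2\pi i/e)$ and fixes the other coordinates. Let $\xi\in Y$ be the image of this point. We use the coordinates of \S\ref{s:perfect} at $\xi$. If $\xi\notin\partial$, we take $k=0$ and use coordinates on $\D$. Put
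$$
N=\frac1e\sum_{j\leq k}\ord_{E'}(q_j)N_j\,,\qquad\text{so that}\qquad\ord_{E'}(D)=e\,\phi(N)\,.
$$

Choose a frame $\eta_1,\ldots,\eta_n$ of $\Omega^1_Y(\log\partial)$ at $\xi$ with $\tau^*\eta_i=\zeta^{b_i}\eta_i$ and $0\leq b_i<e$. Express the pullback of $\eta_i$ in the $\tau$-invariant frame $ds_1/s_1,ds_2,\ldots,ds_n$. The coefficients are holomorphic eigenfunctions of $\tau$, so they are divisible by $s_1^{b_i}$. If $J$ is the determinant of the matrix of coefficients, the ramification formula gives
\begin{equation}\label{eq:ld}
e\,\ld(E)=1+\tfrac1m\ord_{E'}(\sigma)=\ord_{E'}(J)+e\,\phi(N)\geq\sum_ib_i+e\,\phi(N)\,.
\end{equation}

We now identify $\sum b_i$ with an age. Parametrize the punctured $s_1$-axis by $s_1=\exp(2\pi it/e)$, with $\im t$ large, and lift it to a map $t\mapsto p(t)\in\D$ in our chart. Then $p(t+1)=Tp(t)$ for an element $T\in\Gamma$ lifting $\tau$, and $T^e=\exp(eN)$. Hence $T=T_s\exp N$ with $T_s^e=1$.

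The map $\exp(-tN)p(t)$ is a holomorphic function of $s_1$ that extends to $s_1=0$. It intertwines multiplication by $\zeta$ with $T_s$, so its value $p_0$ at $0$ is fixed by $T_s$. If $k=0$, take $x=p_0$. If $k>0$, then $N\in C_P$, and we take $x=\exp(iyN)p_0$. This point is fixed by $T_s$, and it lies in $\D$ for large $y$.

In the second case $T$ fixes $N$, so it normalizes $U_P$ by \ref{S3}. The matrix of $T^*$ in the frame $dz,db$ therefore depends only on $b$, and it equals the matrix of $T_s^*$. The points $x$ and $\xi$ have the same coordinate $b$. So in both cases the eigenvalues of $T_s$ at $x$ are the $\zeta^{b_i}$, and $\sum b_i=e\age_x(T_s)$. This proves the inequality.

If $T=1$, then $e=1$ and $k=0$. The forms $\eta_i$ are then holomorphic, so $J$ vanishes on $E'$, and $\ld(E)\geq1$ by \eqref{eq:ld}.

Finally, let $E\subset\Xp$. We can take $Y'=Y$, so that $J$ is a unit. If $E$ meets $X$, then instead $J$ has a simple zero, and $\ld(E)=1/e$. If $E$ lies in the boundary, it corresponds to a ray spanned by some $M\in\Nc$ with $\phi(M)=1$. Then $N_1=e_0M$, where $e_0$ is the order of $\exp M$ in $\Gamma/\Gamma'$. This element lies in the inertia group, so $\ld(E)=e_0/e\leq1$.
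\end{proof}

\begin{corollary}\label{cor:canonical}
Suppose that every $T\in\Gamma$ whose semisimple part $T_s$ is nontrivial of finite order satisfies one of the following conditions:
\begin{enumerate}[label=(\alph*)]
\item $\age_x(T_s)\geq1$ at every fixed point $x$ of $T_s$, or
\item $T_s^2=1$ and $T\neq T_s$.
\end{enumerate}
Then $\Xp$ has canonical singularities and canonical class $L-D$.
\end{corollary}

\begin{proof}
By Proposition \ref{prop:ld}, it suffices to show that $\age_x(T_s)+\phi(N)\geq1$ whenever $T\neq1$. If $T_s=1$, then $N\in\Nc$, and we use \eqref{eq:phi-one}. Case (a) is immediate. In case (b) the age is at least $1/2$, and $2N\in\Nc$ gives $\phi(N)\geq1/2$.
\end{proof}

Estimates of the following kind go back to Tai \cite{Tai82} and to Gritsenko, Hulek and Sankaran \cite[\S2]{GHS07}. In our range they have short proofs.

\begin{lemma}\label{lem:ages}
Let $t\neq\pm1$ be an element of finite order in $\Sp_{2g}(\QQ)$ with $g\geq12$, or in $\mathrm O^+(V)$ with $n\geq12$. In the second case, assume that $t$ is not a reflection. Then $t$ has age at least $1$ at each of its fixed points.
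\end{lemma}

\begin{proof}
We write $\{\alpha\}$ for the fractional part of $\alpha$, and $\langle\alpha\rangle$ for its distance to $\ZZ$.

\emph{The symplectic case.} The tangent space is $\operatorname{Sym}^2W$, where $W\oplus\overline W\cong\CC^{2g}$. If $t$ has eigenvalues $e^{2\pi i\alpha_j}$ on $W$, its age is $\sum_{i\leq j}\{\alpha_i+\alpha_j\}$. Let $\kappa$ be the largest value of $\langle\alpha_i-\alpha_j\rangle$, attained at $(1,2)$ say. For every $j\neq2$ we have $\{\alpha_1+\alpha_j\}+\{\alpha_2+\alpha_j\}\geq\kappa$. So the age is at least $(g-1)\kappa$, and we may assume that $\kappa<1/11$.

The numbers $2\cos2\pi\alpha_j$ form a Galois-stable set of algebraic integers, of diameter less than $4\pi/11<\sqrt5-1$. The inequality $|s(s-1)|<1$ defines an open interval of length $\sqrt5$, which therefore contains an integer translate of this set. On that translate, $s(s-1)$ is an algebraic integer with all conjugates of absolute value less than $1$, so it vanishes. Hence all $2\cos2\pi\alpha_j$ are integers, and
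$$
\alpha_j\in\{0,\tfrac12,\pm\tfrac13,\pm\tfrac14,\pm\tfrac16\}\pmod\ZZ\,.
$$
If some $\alpha_j$ is $0$ or $\frac12$, then $\kappa<1/11$ forces all of them to be equal, and $t=\pm1$. Otherwise $\langle2\alpha_i\rangle\geq1/3>\kappa$ for all $i$, so no sum $\alpha_i+\alpha_j$ is an integer. Each of the $g(g+1)/2$ terms of the age is then at least $1/12$.

\emph{The orthogonal case.} A fixed point is an isotropic line $l\subset V_\CC$, and the tangent space is $\operatorname{Hom}(l,l^\perp/l)$. Let $t$ act by $e^{2\pi i\alpha}$ on $l$, and with eigenvalues $e^{2\pi i\gamma_j}$ on the complement of $l\oplus\overline l$, which is defined over $\RR$. The age is $\sum_j\{\gamma_j-\alpha\}$. After replacing $t$ by $-t$, we may assume that $|\alpha|\leq1/4$.

If $\alpha=0$, the age is half the number of eigenvalues different from $1$. This is at least $1$, as $t$ is not a reflection. In general, a pair of conjugate eigenvalues contributes at least $2|\alpha|$, and a real eigenvalue contributes at least $|\alpha|$. This settles the case $|\alpha|\geq1/12$.

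If $0<|\alpha|<1/12$, then $e^{2\pi i\alpha}$ has order at least $13$. So $s=2-2\cos2\pi\alpha$ is an algebraic integer of degree at least $3$, with $s<1/2$ and all conjugates in $(0,4)$. Its norm is at least $1$, so at least two of its conjugates exceed $s$. These give two pairs of eigenvalues $e^{\pm2\pi i\gamma}$ with $|\alpha|<\gamma<1/2$. Each pair contributes $1-2\alpha>5/6$.
\end{proof}

\section{Applications to canonical models}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:neat}]
In a neat group, a semisimple part of finite order is trivial. By Corollary \ref{cor:canonical}, $\Xp$ has canonical singularities and canonical class $L-D$. If $fh\geq13$, this class is ample by Theorem \ref{thm:main}. If $F=\QQ$ and $h\geq6$, then Proposition \ref{prop:pairs}(c) gives $wfh\geq6\sqrt5>4\pi$, and Theorem \ref{thm:main} applies again.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:30}]
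By the classification, each irreducible factor of $\D$ has dimension at most $h(h-1)/2$. Suppose that Theorem \ref{thm:neat} does not apply. Then either $f=1$ and $h\leq5$, or $f\geq2$ and $fh\leq12$. In both cases $h\leq6$ and $fh\leq12$. So $G$ is not exceptional, and $\dim X\leq fh(h-1)/2\leq30$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:siegel}]
If the semisimple part of an element of $\Gamma$ has finite order, then it is the image of an element of finite order of $\Sp_{2g}(\QQ)$. By Lemma \ref{lem:ages}, condition (a) of Corollary \ref{cor:canonical} always holds. Since $h=g+1\geq13$, the canonical class $L-D$ is ample by Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orthogonal}]
Let $T\in\Gamma$ have a nontrivial semisimple part $T_s$ of finite order. If $T_s$ is not a reflection, condition (a) of Corollary \ref{cor:canonical} holds by Lemma \ref{lem:ages}. If $T_s$ is a reflection, then $T\neq T_s$ by hypothesis, and condition (b) holds. Since $h=n\geq13$, we conclude by Theorem \ref{thm:main}.
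\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
The period domains have dimension $19$, $20$ or $21$. A subgroup of level $m\geq3$ is torsion-free, so it contains no reflection.
\end{proof}

It remains to show that the bounds on $g$ and $n$ cannot be lowered.

\begin{proposition}\label{prop:sharp}
Let $X=\Ac_{11,\delta}$ for any $\delta$, or let $X=\SO^+(\Lambda)\backslash\D$ for a lattice $\Lambda$ of signature $(2,12)$ that splits off two hyperbolic planes. Then $\Xp$ is not the canonical model of $X$.
\end{proposition}

\begin{proof}
The group $\SO^+(\Lambda)$ contains no reflection, as $\Lambda$ has even rank. In neither case is $\D\to X$ ramified along a divisor. For Siegel space of genus at least $3$ this is classical, and in the orthogonal case it follows from Lemma \ref{lem:ages}. If $\Xp$ were the canonical model, Proposition \ref{prop:ld} would show that its canonical class is $L-D-R$, with $R$ an effective $\QQ$-Cartier divisor supported on the boundary.

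In both cases $h=12$, and there is a homomorphism $\SL_2(\ZZ)\to\Gamma$ through a long root subgroup. In the first case, $\SL_2(\ZZ)$ acts on a rank two orthogonal summand of the symplectic lattice. In the second, it acts by left multiplication on the sum of two hyperbolic planes, viewed as $(M_2(\ZZ),\det)$. We obtain a nonconstant map from the compactified modular curve $Z$ of $\SL_2(\ZZ)$ to $\Xp$, whose image meets $X$.By Lemma \ref{lem:length}(d), the form $\omega$ pulls back to $-h\,\ddc\log\im z$ on $\HH$. Its integral over a fundamental domain is $L\cdot Z=h/12=1$. On the other hand, $D\cdot Z=\phi(M)\geq1$, where $M\in\Nc$ is the logarithm of the monodromy at the cusp. Therefore $(L-D-R)\cdot Z\leq0$, which contradicts ampleness.
\end{proof}

The same curves show that the constant $4\pi$ in Theorem \ref{thm:main} cannot be replaced by any number smaller than $12$.

\end{document}
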